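\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\half}{\tfrac12}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Minimal annuli and Serrin domains]{Conserved quantities for
capillary minimal annuli and Serrin ring domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Gauss map of a minimal annulus that meets the unit sphere at a
constant angle carries a pencil of flat connections. From the two
boundary curves we build a conserved quantity which is entire in the
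spectral parameter, and we count its zeros. We deduce that every such
annulus, and so every immersed free boundary minimal annulus in the
ball, has a plane of symmetry and spectral genus at most two. The
embedded ones have spectral genus at most one and are foliated by
spherical curvature lines. The same method shows that no Serrin ring
domain has level greater than one in the mKdV hierarchy, which answers
a question of Cerezo, Fern\'andez and Mira.
\end{abstract}

\maketitle

\textbf{Keywords:} capillary and free boundary minimal annuli, Serrin's
problem, conserved quantities, spectral genus.

\medskip

\textbf{MSC:} 53A10, 35N25, 37K10.

\section*{Introduction}

A compact minimal surface in the unit ball of $\R^3$ is
\emph{capillary} if it meets the unit sphere at a constant angle, and
has \emph{free boundary} if that angle is a right angle. Discs of this
kind are flat \cite{Nit}. Annuli need not be catenoids: answering
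questions of Nitsche and Wente, Fern\'andez, Hauswirth and Mira
\cite{FHM} found non-rotational free boundary annuli that are immersed,
and non-rotational capillary annuli that are embedded. Their
construction assumes a foliation by spherical curvature lines. There is
a flat counterpart, the doubly connected plane domains on which
Serrin's overdetermined problem can be solved with locally constant
boundary data. Non-radial examples were found in \cite{KS,ABM,CFM}.

Two kinds of classification result are known. The first concerns
embedded annuli with free boundary: Parise and Zhu \cite{PZ} and
Chodosh and Gianocca \cite{CG} have shown that the critical catenoid is
the only one, and by Souam \cite{Sou} it suffices that each boundary
curve be embedded. The second needs no such hypothesis but concludes
only that the spectral genus is finite, in the manner of Pinkall and
Sterling \cite{PS}. This was done by Kilian and Smith \cite{KSm} for
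annuli of constant mean curvature, and by Cerezo, Fern\'andez and Mira
\cite{CFM} for Serrin ring domains and periodic bands. The latter
authors call the genus the \emph{level} of the domain and leave open
whether any level greater than one occurs.

Here we bound the genus. Every immersed capillary minimal annulus has
spectral genus at most two, and a reflection swaps its boundary curves
(Theorem~\ref{th:mirror}). If it is embedded then, whatever the angle,
it has spectral genus at most one, prismatic symmetry and spherical
curvature lines (Theorem~\ref{th:embedded}). Thus the assumption of
\cite{FHM} loses no embedded annulus. Finally, every Serrin ring domain
or periodic band has level at most one (Theorem~\ref{th:serrin}). The
last two bounds are attained by the examples of \cite{FHM,CFM}. We do
not decide whether genus two occurs among immersed annuli.

The method comes from Burstall and Santos \cite{BS}. They study parallel
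sections for the pencil of an isothermic surface without asking that
these be polynomial in the spectral parameter. They control such
sections by their constant inner products, and recognise the special
surfaces as those where a scalar multiple terminates. Their sections are
formal series. Ours are entire functions, so that termination can be
forced by locating enough zeros. Two further ideas are borrowed. Pairing
two integrable boundary conditions to get a conserved quantity is due to
Sklyanin \cite{Skl}, and removing common zeros by Hadamard factorisation
is familiar from the theory of Hill's equation \cite{Hoc}. The new step
is Proposition~\ref{pr:angle}, which finds the zeros with no
self-adjointness available.

\section{Preliminaries}

\subsection{Serrin annuli}

Let $\tilde A$ be the strip $\{w=x+iy:0\le x\le h\}$ and let
$A=\tilde A/iL\Z$. The boundary components $\Gamma_0,\Gamma_1$ lie at
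$x_0=0$ and $x_1=h$. Functions are smooth up to the boundary, and a
function on $\tilde A$ is called \emph{periodic} if it descends to $A$.
A prime denotes $\D/\D w$.

\begin{definition}
A \emph{Serrin annulus} is a pair of real functions $\rho>0$ and $u$ on
$A$ such that
\begin{subequations}
\begin{gather}
\rho\Delta\rho-|\nabla\rho|^2=\eps,\label{eq:gauss}\\
2\rho u_{ww}+4\rho_wu_w=\rho,\label{eq:hopf}\\
u=u_j,\quad \rho u_x=r_j,\quad r_j\rho_x=\rho^2-\sigma_j
\quad\text{on }\Gamma_j,\label{eq:bc}
\end{gather}
\end{subequations}
for real constants $\eps\ge0$, $u_j$, $r_j$, $\sigma_j$ with
$(r_0,r_1)\ne(0,0)$.
\end{definition}

The first equation says that $g=\rho^{-2}|\D w|^2$ has curvature $\eps$.
The second says that the trace-free part of the $g$-Hessian of $u$ is
$\D x^2-\D y^2$.

\subsection{Capillary minimal annuli}\label{sec:cap}

By a \emph{capillary minimal annulus} we mean a smooth conformal minimal
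immersion $X:A\to\R^3$, with unit normal $N$, such that on $\partial A$
we have $|X|=1$ and $X\cdot N$ equal to a single constant in $(-1,1)$.

The boundary curves are curvature lines by Joachimsthal's theorem, so
the Hopf differential is a real constant multiple of $\D w^2$. The
constant is not zero, since otherwise $X$ would be a covering of a flat
disc. After scaling $w$ and choosing the sign of $N$, there is an
orthonormal tangent frame with
\begin{equation}\label{eq:frame}
X_x=\rho e_1,\quad X_y=\rho e_2,\quad N_x=\frac{e_1}{\rho},\quad
N_y=-\frac{e_2}{\rho},\quad \partial_ye_1=\frac{\rho_x}{\rho}e_2.
\end{equation}
Here $g=|\D N|^2$, so \eqref{eq:gauss} holds with $\eps=1$. The support
function $u=X\cdot N$ satisfies
$\operatorname{Hess}_gu+ug=\D X\cdot\D N$, which gives \eqref{eq:hopf}.
Also $\rho u_x=X\cdot e_1$. On $\Gamma_j$ we have $X=r_je_1+u_jN$, and
differentiating in $y$ gives $r_j\rho_x=\rho^2+u_j$. So $(\rho,u)$ is a
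Serrin annulus with
\begin{equation}\label{eq:equal}
u_0=u_1,\qquad \sigma_0=\sigma_1=-u_0,\qquad r_0^2=r_1^2=1-u_0^2>0.
\end{equation}

\subsection{Ring domains and periodic bands}\label{sec:ring}

A \emph{Serrin ring domain} is a smooth bounded doubly connected domain
$\Omega\subset\C$ with a solution of $\Delta U=-2$ such that $U$ and its
normal derivative are constant on each boundary curve. Let
$z:A\to\overline\Omega$ be a conformal diffeomorphism. The differential
$U_{zz}\D z^2$ is holomorphic. It is real along the boundary, because
the Hessian of $U$ is diagonal there in the frame of tangent and normal.
Hence it is a real constant multiple of $\D w^2$. If it vanishes then
$U+\half|z-z_0|^2$ is constant for some $z_0$, and $\Omega$ is bounded
by concentric circles.

Otherwise, after scaling $w$, the functions $\rho=1/|z'|$ and $u=\pm U$
satisfy \eqref{eq:gauss} and \eqref{eq:hopf} with $\eps=0$. Let
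$\sigma=\mp1$ be half the Euclidean Laplacian of $u$. The tangential
entry of the Hessian of $u$ on $\Gamma_j$ is $\sigma-\rho^2$. It is also
the product of the normal derivative $r_j$ and the curvature $-\rho_x$.
Thus \eqref{eq:bc} holds with
\begin{equation*}
\sigma_0=\sigma_1=\sigma\ne0,
\end{equation*}
and $(r_0,r_1)\neq(0,0)$ by the divergence theorem.

A \emph{periodic Serrin band} is a smooth domain bounded by two curves
that are invariant under a common translation, on which the same problem
can be solved. The solution is invariant too, being determined by its
Cauchy data. As above, the quotient is a Serrin annulus with $\eps=0$
and $\sigma_0=\sigma_1\neq0$.

\subsection{The pencil and its conserved quantities}

Fix a Serrin annulus and put
\begin{equation*}
v=-2\rho_w/\rho,\qquad c=c_1+ic_2=-2\rho_{ww}/\rho.
\end{equation*}
From \eqref{eq:gauss}, $c$ is holomorphic and
\begin{equation}\label{eq:v}
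v_w=c+\half v^2,\qquad v_{\bar w}=-\frac{\eps}{2\rho^2},\qquad
\frac{\rho_{yy}}{\rho}=c_1+\half|v|^2+\frac{\eps}{2\rho^2}.
\end{equation}
In the examples, $c$ is the Schwarzian derivative of the Gauss map or of
$z$. Together with $\D w^2$, this map is an isothermic surface in $S^2$,
and the equations of \cite{BS} for a parallel section of its pencil
reduce to
\begin{equation}\label{eq:pencil}
2\gamma_{ww}=(t-c)\gamma,\qquad
2\gamma_{\bar w\bar w}=(t-\bar c)\gamma.
\end{equation}
We work directly with these equations.

For $t\in\C$, let $E_t$ be the space of complex solutions of
\eqref{eq:pencil} on $\tilde A$. A solution is determined by
$\gamma,\gamma_w,\gamma_{\bar w},\gamma_{w\bar w}$ at one point.
Therefore $E_t$ has dimension four and is spanned by the products
$\psi\bar\chi$, where $\psi$ is a holomorphic solution of Hill's
equation
\begin{equation}\label{eq:hill}
2\psi''=(t-c)\psi
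\end{equation}
and $\chi$ solves the same equation at $\bar t$. The inner product on
$E_t$ is the polarisation of
\begin{equation*}
(\gamma,\gamma)=\gamma_x^2+\gamma_y^2-\gamma\Delta\gamma,
\end{equation*}
which is constant by \eqref{eq:pencil}. In particular $\rho\in E_0$ and
$(\rho,\rho)=-\eps$.

Along a vertical line, $(\gamma,\gamma_y,\gamma_x,\gamma_{xx})$ solves
the linear system
\begin{equation}\label{eq:line}
\gamma_{yy}=\gamma_{xx}-2(t-c_1)\gamma,\qquad
\partial_y\gamma_x=c_2\gamma,\qquad
\partial_y\gamma_{xx}=c_{2,x}\gamma+c_2\gamma_x.
\end{equation}
By dimension, each solution of this system comes from exactly one
element of $E_t$.

The product of two solutions of \eqref{eq:hill} satisfies
\begin{equation}\label{eq:cq}
p'''+2(c-t)p'+c'p=0.
\end{equation}
For any solution of \eqref{eq:cq}, the expression
$R(p)=p'^2-2pp''+2(t-c)p^2$ is independent of $w$. For a product it is
the square of the Wronskian of the factors.

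\begin{definition}
A \emph{conserved quantity} is a family $p(t)$ of holomorphic solutions
of \eqref{eq:cq} on $A$. The \emph{spectral genus} of a Serrin annulus
is the least degree of a non-zero conserved quantity that is polynomial
in $t$.
\end{definition}

As in \cite{BS}, there is always a formal conserved quantity, fixed up
to sign by prescribing the constant $R(p)$. For $R(p)=2t$ it is the
series of Gelfand and Dickey \cite{GD},
\begin{equation*}
1+\tfrac12c\,t^{-1}+\tfrac14\bigl(c''+\tfrac32c^2\bigr)t^{-2}+\cdots.
\end{equation*}
The spectral genus is finite when a scalar multiple of this series
terminates. For example, genus at most two means that, for some
constants $s_0,s_1,s_2$,
\begin{equation*}
c''''+5cc''+\tfrac52c'^2+\tfrac52c^3
+s_2\bigl(c''+\tfrac32c^2\bigr)+s_1c+s_0=0.
\end{equation*}

\section{Entire conserved quantities}\label{sec:entire}

Each boundary curve of a Serrin annulus provides a periodic parallel
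section of the pencil.

\begin{proposition}\label{pr:boundary}
For $j=0,1$ and $t\in\C$, there is a unique $\gamma^j(t)\in E_t$ with
\begin{equation}\label{eq:data}
\gamma^j=\rho,\qquad \gamma^j_x=\rho_x+tr_j,\qquad
\gamma^j_{xx}=\rho_{xx}+2t\rho\qquad\text{on }\Gamma_j.
\end{equation}
It is periodic, entire in $t$ and real for real $t$. Moreover:
\begin{enumerate}
\item\label{it:norm} $(\gamma^j,\gamma^j)=r_j^2t^2-2\sigma_jt-\eps$;
\item\label{it:taylor} $\gamma^j=\rho\bigl(1+t(u-u_j)\bigr)+O(t^2)$ as
$t\to0$;
\item\label{it:growth} for $t=k^2/2$ with $|k|\ge1$,
\begin{equation*}
|k|\,|\gamma^j|+|\gamma^j_{\bar w}|\le C|k|^2e^{|\re k|\,|x-x_j|}.
\end{equation*}
\end{enumerate}
\end{proposition}

\begin{proof}
Substitute \eqref{eq:data} into \eqref{eq:line} and use $\rho\in E_0$.
The first two equations hold at once. The third reduces to
\begin{equation}\label{eq:c2}
r_jc_2=2\rho_y\qquad\text{on }\Gamma_j.
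\end{equation}
Since $\rho_{xy}=c_2\rho$, this is the $y$-derivative of the last
equation in \eqref{eq:bc}. So $\gamma^j$ exists and is unique. It
inherits periodicity, reality and holomorphic dependence on $t$ from its
data. Evaluation on $\Gamma_j$ gives (\ref{it:norm}).

Both $\partial_t\gamma^j|_{t=0}$ and, by \eqref{eq:hopf},
$\rho(u-u_j)$ are real solutions of $2f_{ww}+cf=\rho$. Their difference
lies in $E_0$ and vanishes on $\Gamma_j$ with its $x$-derivative. By
\eqref{eq:line} its second $x$-derivative vanishes there too, so it is
zero. This proves (\ref{it:taylor}).

Let $\chi_0,\chi_1$ solve \eqref{eq:hill} with initial data $(1,0)$ and
$(0,1)$ at $w_0\in\Gamma_j$. Variation of constants and Gronwall's
inequality give, on the horizontal segment through $w_0$,
\begin{equation*}
|\chi_a^{(b)}|\le C|k|^{b-a}e^{|\re k|\,|x-x_j|/2},\qquad a,b\in\{0,1\}.
\end{equation*}
Now
$\gamma^j=\sum_{a,b}(\partial_w^a\partial_{\bar w}^b\gamma^j)(w_0)\,
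\chi_a(t)\overline{\chi_b(\bar t)}$. The coefficient with $a=b=0$ is
bounded and the other three are $O(|k|^2)$. This gives
(\ref{it:growth}).
\end{proof}

We combine the two sections by setting
\begin{equation*}
\xi=\gamma^0\gamma^1_{\bar w}-\gamma^1\gamma^0_{\bar w}.
\end{equation*}
When the $\gamma^j$ are expanded in products $\psi\bar\chi$, the
antiholomorphic factors enter $\xi$ only through their Wronskians, which
are constant. Thus $\xi$ is a sum of products of solutions of
\eqref{eq:hill}. It is therefore a conserved quantity, entire in $t$,
and
\begin{equation}\label{eq:xigrowth}
|\xi(k^2/2)|\le C|k|^3e^{h|\re k|},\qquad|k|\ge1.
\end{equation}
By Proposition~\ref{pr:boundary}(\ref{it:taylor}),
$\gamma^1-(1+t(u_0-u_1))\gamma^0=t^2\delta$, where $\delta$ is entire in
$t$ and real for real $t$. So $\xi$ has a double zero at the origin:
\begin{equation}\label{eq:double}
\xi=t^2(\gamma^0\delta_{\bar w}-\delta\gamma^0_{\bar w}).
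\end{equation}

We look for more zeros on the negative real axis. Define the continuous
function $\ell(t)\ge0$ by requiring that the eigenvalues of the
monodromy $w\mapsto w+iL$ of \eqref{eq:hill} have moduli
$e^{\pm\ell L/2}$. When $\ell>0$, let $\psi_\pm$ be corresponding
eigenvectors and put $W=\psi_+'\psi_--\psi_+\psi_-'$.

\begin{lemma}\label{le:floquet}
Let $t=-\kappa^2/2$ with $\kappa>0$ large. Then
$\ell=\kappa+O(1/\kappa)$, the solutions $\psi_\pm$ have no zeros, and
$2\psi_\pm'/\psi_\pm=\mp i\kappa+O(1/\kappa)$ uniformly on $A$.
\end{lemma}

\begin{proof}
The substitution $2\psi'/\psi=\mp i\kappa+f$ turns \eqref{eq:hill} into
$f'\mp i\kappa f=-(c+\half f^2)$. This equation is solved by any fixed
point of
\begin{equation*}
f\longmapsto\mp i\int_0^\infty e^{-\kappa s}
\bigl(c+\half f^2\bigr)(w\mp is)\,\D s.
\end{equation*}
For large $\kappa$ this map is a contraction of the unit ball in the
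space of continuous functions on $A$ that are holomorphic inside. Its
fixed point is $O(1/\kappa)$. Integrating gives two solutions without
zeros, whose multipliers have moduli
$\exp(\pm\kappa L/2+O(1/\kappa))$.
\end{proof}

Let $(-\infty,t_*)$ be the largest interval of this form on which
$\ell>0$.

\begin{proposition}\label{pr:angle}
We have $t_*\le0$ and $\ell(t_*)=0$. For $t<t_*$, the solutions
$\psi_\pm$ have no zeros on $\tilde A$. Writing $\psi_+/\psi_-=e^F$,
there are unique constants $a_j>0$ and $\phi_j\in\R$ with
\begin{equation}\label{eq:sine}
\gamma^j=a_j|\psi_+\psi_-|\sin(\im F-\phi_j),\qquad
0<\im F-\phi_j<\pi\ \text{ on }\Gamma_j,
\end{equation}
and $(\gamma^j,\gamma^j)=a_j^2|W|^2$. The angle
$\Theta=\phi_0-\phi_1$ is a continuous function of $t$, and
\begin{equation}\label{eq:angle}
|\Theta-h\ell|<\pi.
\end{equation}
\end{proposition}

\begin{proof}
Let $t$ be real with $\ell(t)>0$. The monodromy multiplies
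$|\psi_\pm|^2$ by $e^{\pm\ell L}\neq1$, so these two products are absent
from the real periodic function $\gamma^j$. Hence
\begin{equation}\label{eq:mu}
\gamma^j=\im(\mu_j\psi_+\overline{\psi_-}),\qquad\mu_j\in\C\setminus\{0\},
\end{equation}
and $(\gamma^j,\gamma^j)=|\mu_jW|^2>0$. At $t=0$ this inner product is
$-\eps\le0$, so $\ell(0)=0$. The assertions on $t_*$ follow.

Since $\gamma^j=\rho>0$ on $\Gamma_j$, \eqref{eq:mu} shows that
$\psi_\pm$ have no zeros on either boundary curve. They can be chosen to
depend continuously on $t$ locally. By the argument principle, applied
to the periodic functions $\psi_\pm'/\psi_\pm$, their numbers of zeros
in $A$ are constant on $(-\infty,t_*)$. Both numbers are zero by
Lemma~\ref{le:floquet}.

Write $\mu_j=a_je^{-i\phi_j}$. The sine in \eqref{eq:sine} is positive
along the line $x=x_j$, so exactly one choice of $\phi_j$ gives the
stated inequalities. Rescaling $\psi_\pm$ or changing the branch of $F$
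shifts $\phi_0$ and $\phi_1$ equally. Thus $\Theta$ is well defined and
continuous.

Finally, $\re F$ increases by $\ell L$ over a period, and
$\partial_x\im F=-\partial_y\re F$. Let $\langle\,\cdot\,\rangle_j$
denote the mean over $x=x_j$, $0\le y\le L$. Then
$\langle\im F\rangle_0-\langle\im F\rangle_1=h\ell$, and so
\begin{equation*}
\Theta-h\ell=\langle\im F-\phi_1\rangle_1-\langle\im F-\phi_0\rangle_0.
\end{equation*}
Both means lie in $(0,\pi)$, which gives \eqref{eq:angle}.
\end{proof}

For $t<t_*$, substituting \eqref{eq:mu} into the definition of $\xi$
gives
\begin{equation}\label{eq:xisine}
\xi=-\tfrac i2a_0a_1\overline W\sin\Theta\;\psi_+\psi_-,\qquad
R(\xi)=-\tfrac14a_0^2a_1^2|W|^4\sin^2\Theta\le0.
\end{equation}
By \eqref{eq:angle}, $\Theta\to\infty$ as $t\to-\infty$, while
$\limsup\Theta\le\pi$ as $t\to t_*$. In particular $\xi\not\equiv0$. For
each integer $n\ge2$, let $t_n=-\kappa_n^2/2$, $\kappa_n>0$, be the
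largest solution of $\Theta=n\pi$. Then $0>t_2>t_3>\cdots$, and
$t_n\to-\infty$ because $\ell(t_n)\to\infty$. From \eqref{eq:angle},
\eqref{eq:xisine} and Lemma~\ref{le:floquet},
\begin{equation}\label{eq:zeros}
\xi(t_n)\equiv0,\qquad h\kappa_n\le(n+1)\pi+o(1).
\end{equation}

These are nearly all the zeros that \eqref{eq:xigrowth} allows, as the
next lemma shows.

\begin{lemma}\label{le:count}
Let $f\not\equiv0$ be entire, with
$|f(k^2/2)|\le C|k|^se^{H|\re k|}$ for $|k|\ge1$. Suppose that $f$
vanishes to order at least $m$ at $0$, and vanishes at distinct points
$-\nu_n^2/2$, $n\ge1$, where $0<H\nu_n\le(n+\beta)\pi+o(1)$ and
$\beta\geq0$. Then $f$ is the product of
\begin{equation*}
\varphi(t)=t^m\prod_{n\ge1}\bigl(1+2t/\nu_n^2\bigr)
\end{equation*}
and a polynomial of degree at most $\half(s+1)+\beta-m$. In particular,
this number is not negative.
\end{lemma}

\begin{proof}
Suppose that $f$ has at least $d$ further zeros, counted with
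multiplicity. Jensen's formula for $k\mapsto f(k^2/2)$ on $|k|=r$ gives
\begin{equation*}
2(m+d)\log r+2\sum_n\log^+\frac r{\nu_n}
\le s\log r+\frac{2Hr}\pi+O(1).
\end{equation*}
For $\beta'>\beta$, we have $H\nu_n\le(n+\beta')\pi$ for all large $n$.
Stirling's formula then gives
\begin{equation*}
\sum_n\log^+\frac r{\nu_n}\ge\frac{Hr}\pi-(\beta'+\half)\log r-O(1).
\end{equation*}
Let $r\to\infty$ and then $\beta'\to\beta$ to get
$d\le\half(s+1)+\beta-m$. Since $f$ has order at most $\half$,
Hadamard's theorem completes the proof.
\end{proof}

\begin{theorem}\label{th:genus}
For every Serrin annulus, $\xi=\varphi(t)\,p(t)$, where
$\varphi=t^2+O(t^3)$ is a real entire function of $t$ alone and $p$ is a
non-zero polynomial conserved quantity of degree at most $2$. One may
take $p$ of degree at most $1$ in either of the following cases:
\begin{enumerate}
\item\label{it:extra} $\xi(t_1)\equiv0$ for some $t_1\in(t_2,0)$;
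\item\label{it:limit} $\Theta-h\ell\to0$ as $t\to-\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
At each point of $A$ where $\xi$ does not vanish for all $t$, apply
Lemma~\ref{le:count} with $s=3$, $H=h$ and $m=2$, using
\eqref{eq:xigrowth} and \eqref{eq:double}. The bound on the degree is
then $\beta$. In general, \eqref{eq:zeros} lets us take
$\nu_n=\kappa_{n+1}$ and $\beta=2$. In case (\ref{it:extra}), write
$t_1=-\kappa_1^2/2$ and take $\nu_n=\kappa_n$, $\beta=1$. In case
(\ref{it:limit}) we have $h\kappa_n=n\pi+o(1)$, so we take
$\nu_n=\kappa_{n+1}$, $\beta=1$. In each case $\varphi$ is independent
of the point, so $p=\xi/\varphi$ is holomorphic and solves
\eqref{eq:cq}.
\end{proof}

\section{Annuli of spectral genus at most one}\label{sec:one}

Throughout this section we assume that the polynomial $p$ of
Theorem~\ref{th:genus} has degree at most $1$. We also fix $j$ with
$r_j\ne0$.

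\begin{lemma}\label{le:cauchy}
If a map $y\mapsto\pm y+y_0$ preserves $\rho|_{\Gamma_j}$, then it
preserves $\rho$.
\end{lemma}

\begin{proof}
By \eqref{eq:bc} and \eqref{eq:gauss}, $\rho|_{\Gamma_j}$ determines the
$2$-jet of $\rho$ along $\Gamma_j$. It therefore determines the
holomorphic function $c$, and then $\rho$ as an element of $E_0$. The
transformed function satisfies the same equations with the same boundary
values.
\end{proof}

\begin{proposition}\label{pr:lame}
Either $\rho$ is independent of $y$, or there are real constants $b,e$
such that $q=c+b$ satisfies
\begin{equation}\label{eq:lame}
q''+\tfrac32q^2-2bq=e
\end{equation}
and the function $\lambda=q'+vq$ is real.
\end{proposition}

\begin{proof}
If $c$ is constant, then \eqref{eq:c2} and periodicity make $\rho$
constant on $\Gamma_j$, and Lemma~\ref{le:cauchy} applies. So suppose
that $c$ is not constant. With $p=p_1t+p_0$, \eqref{eq:cq} reads
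\begin{equation*}
p_1'=0,\qquad 2p_0'=c'p_1,\qquad p_0'''+2cp_0'+c'p_0=0.
\end{equation*}
If $p_1=0$ these force $p=0$. Hence $p=a(2t+q)$ with $q=c+b$, for
constants $a\neq0$ and $b$. Expanding,
\begin{equation*}
R(p)=a^2\bigl(8t^3+8bt^2-4(q''+\tfrac32q^2-2bq)t+\cdots\bigr).
\end{equation*}
The coefficients are constants. By \eqref{eq:xisine}, this cubic is real
and non-positive for $t<t_*$. Thus $a$ and $b$ are real, and
\eqref{eq:lame} holds with $e$ real.

Finally, \eqref{eq:double} gives
$aq=\rho\delta_{\bar w}-\delta\rho_{\bar w}$, where now
$\delta=\delta(0)$. Therefore
\begin{equation*}
a\lambda=\rho\delta_{w\bar w}-\delta\rho_{w\bar w}
-2\re(\rho_w\delta_{\bar w})+2\delta|\rho_w|^2/\rho,
\end{equation*}
which is real.
\end{proof}

Equation \eqref{eq:lame} says that $c+4\wp$ is constant, for a translate
$\wp$ of a possibly degenerate Weierstrass function. The reality of
$\lambda$ carries the boundary condition into the interior.

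\begin{theorem}\label{th:one}
Under the assumption of this section:
\begin{enumerate}
\item\label{it:fol} on each circle $x=\mathrm{const}$ there is a
relation $\alpha_1\rho_x+\alpha_2\rho^2+\alpha_3=0$ with real constant
coefficients and $(\alpha_1,\alpha_2)\ne(0,0)$;
\item\label{it:dih} either $\rho$ is independent of $y$, or, for some
$n\geq1$, $\rho|_{\Gamma_j}$ has exactly $2n$ critical points and $\rho$
is invariant under a dihedral group of order $2n$ acting on $y$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume the second alternative of Proposition~\ref{pr:lame}. Since
$\lambda$ is real, $\lambda_w=\overline{\lambda_{\bar w}}$. By
\eqref{eq:v}, this is
\begin{equation*}
q''+cq+\half v^2q+vq'=-\eps\bar q/2\rho^2.
\end{equation*}
We take imaginary parts. From \eqref{eq:lame},
$\im(q''+cq)=-c_1c_2$. From $\im q'=-\im(vq)$,
\begin{equation*}
\im\bigl(\half v^2q+vq'\bigr)=\im v\,\re q'-\half|v|^2c_2.
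\end{equation*}
Now $\im v=\rho_y/\rho$ and $\re q'=c_{2,y}$. With the last equation of
\eqref{eq:v}, we obtain
\begin{equation*}
\rho_y\,c_{2,y}=c_2\,\rho_{yy}.
\end{equation*}
On an interior circle these functions are real analytic. So either
$\rho$ is constant on that circle, or $c_2$ is a constant multiple of
$\rho_y$ there. In the second case we integrate $\rho_{xy}=c_2\rho$.
Together with \eqref{eq:bc}, this proves (\ref{it:fol}).

The equation $\im\lambda=0$ can be written as
$\partial_y(\re q/\rho)=-c_2\rho_x/\rho^2$. On $\Gamma_j$, by
\eqref{eq:bc} and \eqref{eq:c2}, the right side is
$-2r_j^{-2}(1-\sigma_j\rho^{-2})\rho_y$. Hence $c_1$ is a polynomial in
$\rho$ along $\Gamma_j$. The last equation of \eqref{eq:v} now expresses
$\rho_{yy}$ there as a smooth function of $\rho$ and $\rho_y^2$. By
uniqueness for this differential equation, $\rho|_{\Gamma_j}$ is even
about each of its critical points. If it is not constant, it therefore
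has exactly two critical points in each least period $L/n$.
Lemma~\ref{le:cauchy} gives (\ref{it:dih}).
\end{proof}

\section{Minimal annuli and ring domains}

\subsection{Minimal annuli}

We return to the setting of Section~\ref{sec:cap}, and write $\Gamma$
for the middle circle $x=h/2$. The equalities \eqref{eq:equal} allow a
second count of zeros.

\begin{theorem}\label{th:mirror}
A capillary minimal annulus has spectral genus at most $2$. It is
symmetric in a plane through the origin which contains $X(\Gamma)$, and
this symmetry swaps the two boundary curves.
\end{theorem}

\begin{proof}
The first assertion is Theorem~\ref{th:genus}. For the second, put
$\gamma^\pm=\gamma^0\pm\gamma^1$. By \eqref{eq:equal} and
Proposition~\ref{pr:boundary}, we have $(\gamma^+,\gamma^-)=0$ and
$\gamma^-=O(t^2)$. In particular $a_0=a_1$ in \eqref{eq:sine}, so
$\gamma^-(t_{2n})=0$ for all $n\ge1$.

At a point of $\Gamma$, apply Lemma~\ref{le:count} to $\gamma^-$ with
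\begin{equation*}
s=1,\quad H=h/2,\quad m=2,\quad\nu_n=\kappa_{2n},\quad\beta=\half.
\end{equation*}
The bound on the degree is $-\half$. Therefore
\begin{equation}\label{eq:minus}
\gamma^-=0\quad\text{on }\Gamma,\text{ for all }t.
\end{equation}

Take $t<t_*$ with $\sin\Theta\ne0$, so that $\gamma^-\ne0$. By
\eqref{eq:line}, along $\Gamma$ we have $\gamma^-_{xx}=0$, the
derivative $\gamma^-_x$ is a constant, necessarily non-zero, and
$c_2\gamma^-_x=0$. Thus $c$ is real on $\Gamma$. Moreover
$0=(\gamma^+,\gamma^-)=\gamma^+_x\gamma^-_x$ there. By analyticity in
$t$,
\begin{equation}\label{eq:plus}
\gamma^+_x=0\quad\text{on }\Gamma,\text{ for all }t.
\end{equation}
The terms of order $0$ and $1$ in $t$ give $\rho_x=u_x=0$ on $\Gamma$.
By \eqref{eq:frame}, $e_1$ is then a constant vector along $\Gamma$,
orthogonal to $X$. Let $S$ be the reflection in the plane through the
origin with this normal. The harmonic maps $X(h-\bar w)$ and $SX(w)$
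have the same Cauchy data on $\Gamma$, so they agree.
\end{proof}

Embeddedness supplies one more zero of $\xi$. As in \cite{FHM}, we count
planes among spheres.

\begin{theorem}\label{th:embedded}
An embedded capillary minimal annulus has spectral genus at most $1$ and
is foliated by spherical curvature lines. Either it is a piece of a
catenoid, or it is invariant under a prismatic group
$D_n\times\Z_2\subset\mathrm O(3)$ of order $4n$, with $n\ge2$.
\end{theorem}

\begin{proof}
The plane curve $X(\Gamma)$ is simple, with speed $\rho$ and curvature
$\rho^{-2}$. Hence $\int_\Gamma\D y/\rho=2\pi$. Along $\Gamma$,
\eqref{eq:hill} is the real equation $\psi_{yy}+\half(t-c)\psi=0$. Using
\eqref{eq:v} and $\rho_x=0$, one checks that at $t=0$ it has the
solutions
\begin{equation*}
\sqrt\rho\,\sin\Bigl(\frac12\int_{y_0}^y\frac{\D y}\rho\Bigr),
\end{equation*}
which are positive on $(y_0,y_0+L)$. By Sturm's comparison theorem, for
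$t<0$ no non-zero real solution vanishes at both $y_0$ and $y_0+L$.

We claim that if $t<0$ and $\gamma^+(t)$ vanishes at a point of
$\Gamma$, then $\gamma^+(t)=0$. The restriction of $\gamma^+$ to
$\Gamma$ is a real quadratic form in a basis of real solutions. As it
has a zero, the form is not definite, so the restriction is a product
$\chi_1\chi_2$ of real solutions. Suppose that neither factor is zero.
The product is periodic, so the monodromy permutes the lines spanned by
the factors. It cannot swap two distinct lines while fixing the product,
since its determinant is $1$. Thus both factors are eigenvectors. One of
them has a zero, and hence two zeros at distance $L$, which is
impossible. So $\gamma^+$ vanishes on $\Gamma$, and the claim follows
from \eqref{eq:plus} and \eqref{eq:line}.

Now take $t=t_2$. We may choose $\psi_\pm$ real on $\Gamma$. Then
$\im F$ is constant on $\Gamma$ and, by Schwarz reflection, equals there
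the average of its values at $iy$ and $h+iy$. Since $\Theta=2\pi$, the
function $\im F-\phi_0$ lies in $(0,\pi)$ on $\Gamma_0$ and in
$(-2\pi,-\pi)$ on $\Gamma_1$. It therefore lies in $(-\pi,0)$ on
$\Gamma$. By \eqref{eq:sine} and \eqref{eq:minus},
$\gamma^+(t_2)=2\gamma^0(t_2)<0$ on $\Gamma$. On the other hand,
$\gamma^+(0)=2\rho>0$. The claim now gives $t_1\in(t_2,0)$ with
$\gamma^0(t_1)=-\gamma^1(t_1)$, so that $\xi(t_1)\equiv0$. By
Theorem~\ref{th:genus}(\ref{it:extra}), the spectral genus is at most
$1$ and Theorem~\ref{th:one} applies.

By \eqref{eq:frame}, the relation in Theorem~\ref{th:one}(\ref{it:fol})
says that $\alpha_1e_1+\alpha_2X-\alpha_3N$ is constant along the
curvature line $x=\mathrm{const}$. That line lies on a sphere if
$\alpha_2\ne0$ and in a plane if $\alpha_2=0$.

The symmetries in Theorem~\ref{th:one}(\ref{it:dih}) preserve both
fundamental forms, so they are induced by isometries of $\R^3$. These
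fix the origin, which is the point $X-r_je_1-u_jN$ for every point of
$\Gamma_j$, and they commute with $S$. If $\rho$ is independent of $y$,
the annulus is rotational and so a piece of a catenoid. Otherwise, the
simple closed curve $X(\Gamma_j)$ has geodesic curvature
$\pm(u_j+\rho^{-2})/r_j$ in the unit sphere, and so has exactly $2n$
vertices. The four-vertex theorem, transferred to the sphere by
stereographic projection, gives $n\ge2$.
\end{proof}

It is shown in \cite{FHM} that the critical catenoid is the only
embedded free boundary minimal annulus foliated by spherical curvature
lines. So the right-angled case of Theorem~\ref{th:embedded} recovers
the uniqueness theorem of \cite{PZ,CG}, which we have not used.

\subsection{Ring domains}

For plane domains the data on the two boundary curves may differ, and
the reflection argument is not available. We use instead that $v$ is
holomorphic when $\eps=0$. In the terminology of \cite{CFM}, a domain
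has level at most one if $\eta=z''/2z'$ satisfies
\begin{equation}\label{eq:mkdv}
\eta''-2\eta^3=s_0+s_1\eta
\end{equation}
for some constants $s_0,s_1$.

\begin{theorem}\label{th:serrin}
Every Serrin ring domain and every periodic Serrin band satisfies
\eqref{eq:mkdv} with real $s_0,s_1$. A Serrin ring domain is either bounded by
concentric circles or invariant under a dihedral group of order
$2n\ge4$.
\end{theorem}

\begin{proof}
For concentric circles, $\eta$ is constant. So, by
Section~\ref{sec:ring}, we may assume that we have a Serrin annulus with
$\eps=0$, $\sigma_0=\sigma_1=\sigma\ne0$ and $v=2\eta$. For $t<t_*$,
define periodic functions
\begin{equation*}
M=2\psi_-'/\psi_-+v\quad\text{on }A,\qquad
Z_j=\rho M-tr_j\quad\text{on }\Gamma_j.
\end{equation*}
Note that $M$ is holomorphic. From \eqref{eq:mu},
$2i(\gamma^j_w\psi_--\gamma^j\psi_-')=\mu_jW\overline{\psi_-}$. On
$\Gamma_j$, by \eqref{eq:data}, this becomes
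$Z_j\psi_-=i\mu_jW\overline{\psi_-}$. Taking moduli gives
\begin{equation}\label{eq:Zmod}
|Z_j|^2=r_j^2t^2-2\sigma t.
\end{equation}
Next take arguments and average, using any continuous branches of
$\arg Z_j$. As in Proposition~\ref{pr:angle}, the Cauchy--Riemann
equations give
$\langle\arg\psi_-^2\rangle_1-\langle\arg\psi_-^2\rangle_0=h\ell$. Since
$\arg\mu_j\equiv-\phi_j$, we find
\begin{equation}\label{eq:Zarg}
\Theta-h\ell\equiv\langle\arg Z_1\rangle_1-\langle\arg Z_0\rangle_0
\pmod{2\pi}.
\end{equation}
By \eqref{eq:angle}, this is an equality whenever the right side has
modulus less than $\pi$.

Suppose first that $\sigma<0$. Then $r_j\rho_x>0$ on $\Gamma_j$. Since
$\log\rho$ is harmonic, $\rho_x/\rho$ has the same mean on $\Gamma_0$
and $\Gamma_1$, so $r_0r_1>0$. By Lemma~\ref{le:floquet},
$Z_j/|t|\to r_j$ uniformly as $t\to-\infty$. Hence \eqref{eq:Zarg} gives
$\Theta-h\ell\to0$, which is case (\ref{it:limit}) of
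Theorem~\ref{th:genus}.

Suppose now that $\sigma>0$. We have $\rho M=Z_j(1+tr_j/Z_j)$ on
$\Gamma_j$ and, by \eqref{eq:Zmod},
\begin{equation*}
\Bigl|\frac{tr_j}{Z_j}\Bigr|^2=\frac{r_j^2|t|}{r_j^2|t|+2\sigma}<1.
\end{equation*}
So $M$ has no zeros on $\partial A$. Its number of zeros in $A$ is then
independent of $t<t_*$, and is zero by Lemma~\ref{le:floquet}. Since
$\log|M|$ is periodic, a continuous branch of $\arg M$ has equal means
on $\Gamma_0$ and $\Gamma_1$. For $t\in[t_2,t_*)$, the ratios above stay
away from $1$. We may therefore choose $\arg Z_j$ within $\omega$ of
$\arg M$, where $\omega<\pi/2$ is independent of $t$. Then
\eqref{eq:Zarg} gives $|\Theta-h\ell|\le2\omega$, and so $\Theta<\pi$
near $t_*$. Consequently $\Theta(t_1)=\pi$ for some $t_1\in(t_2,t_*)$.
By \eqref{eq:xisine}, this is case (\ref{it:extra}) of
Theorem~\ref{th:genus}.

In both cases Section~\ref{sec:one} applies. If $\rho$ is independent of
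$y$, the holomorphic function $v$ is a real constant. Then
\eqref{eq:mkdv} is trivial, and a ring domain is bounded by concentric
circles. Otherwise, by \eqref{eq:v}, the function of
Proposition~\ref{pr:lame} is
\begin{equation*}
\lambda=v''-\half v^3+bv.
\end{equation*}
Being real and holomorphic, it is constant. This is \eqref{eq:mkdv} with
$s_0=\lambda/2$ and $s_1=-b$.

For a ring domain, the symmetries in
Theorem~\ref{th:one}(\ref{it:dih}) are isometries of $\Omega$, and so
restrictions of isometries of the plane. A boundary curve with
$r_j\neq0$ has curvature $(\sigma-\rho^2)/r_j$, and so has exactly $2n$
vertices. The four-vertex theorem gives $n\ge2$.
\end{proof}

\end{document}
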